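\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pre}[2]{{}^{#1}#2}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\src}{src}
\DeclareMathOperator{\trg}{trg}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\EM}{EM}

\begin{document}

\title[Embeddability and isomorphism on uncountable structures]{Embeddability is universal at every cardinal, \\ and isomorphism is complete when $\kappa^\omega=\kappa$}
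\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calderoni, Mildenberger and Motto Ros proved that embeddability between structures of size $\kappa$ is strongly invariantly universal when $\kappa^{<\kappa}=\kappa>\omega$. We prove this for every infinite cardinal, with sentences of $\LL_{\kappa^+\omega}$ in place of $\LL_{\kappa^+\kappa}$. If $\kappa^\omega=\kappa$, we show in addition that an analytic equivalence relation and any analytic quasi-order containing it are reduced by a single Borel map to isomorphism and embeddability. If $2^{<\kappa}=\kappa>\omega$, these results hold for set-theoretical trees. Finally, we prove in $\mathsf{ZFC}$ that for $\kappa^{<\kappa}=\kappa>\omega$ the isomorphism relation of every countable unstable theory is a complete analytic equivalence relation. This answers a question of Calderoni, Mildenberger and Motto Ros, and one of Hyttinen, Kulikov and Moreno.
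\end{abstract}

\maketitle

\section{Introduction}

For countable structures, isomorphism and bi-embeddability have very different complexity. Louveau and Rosendal~\cite{LR} showed that embeddability of countable graphs is a complete analytic quasi-order. Friedman and Motto Ros~\cite{FMR} showed that its restrictions to $\LL_{\omega_1\omega}$-elementary classes realize all analytic quasi-orders. Isomorphism, on the other hand, has Borel classes, and so is not a complete analytic equivalence relation.

Generalized descriptive set theory asks the same questions about structures of uncountable size $\kappa$. The results on embeddability were extended to weakly compact $\kappa$ by Motto Ros~\cite{MR}, and to all uncountable $\kappa$ with $\kappa^{<\kappa}=\kappa$ by Calderoni, Mildenberger and Motto Ros~\cite{CMM}. The main theorem of~\cite{CMM} says that for such $\kappa$ embeddability is \emph{strongly invariantly universal}: each analytic quasi-order on $\pre{\kappa}{2}$ is classwise Borel isomorphic to embeddability on the models of some $\LL_{\kappa^+\kappa}$-sentence. The trees built there are ill-founded, and \cite[Question~8.4]{CMM} asks about the complexity of embeddability between set-theoretical trees. For other cardinals, Andretta and Motto Ros~\cite{AM} obtained results of this kind for $\kappa$-Souslin quasi-orders on Polish spaces.

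Completeness of isomorphism has so far required extra hypotheses. Hyttinen and Kulikov~\cite{HK} proved it for dense linear orders under $V=L$. Hyttinen, Kulikov and Moreno~\cite{HKM} proved it for dense linear orders of weakly compact size. Earlier, Shelah and V\"ais\"anen~\cite{SV} had coded $\Sigma^1_1$ equivalence relations at an inaccessible $\kappa$ into isomorphism of structures with $\kappa$-many relations of arity $<\kappa$. For general unstable theories, completeness is known for suitable $\kappa$ in $L$ and in certain forcing extensions~\cite{HKM,Mor}. The introduction of~\cite{HKM} leaves open whether, consistently, there is an uncountable $\kappa=\kappa^{<\kappa}$ at which no isomorphism relation is complete.

We treat both relations by one construction. Throughout, the Borel subsets of $\pre{\kappa}{2}$ are those generated by the coordinates under complements and unions of size $\kappa$. When $2^{<\kappa}=\kappa$, so in particular in the setting of~\cite{CMM} and at singular strong limit cardinals, this gives the usual Borel and analytic sets of the bounded topology.

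\begin{maintheorem}
Let $\kappa$ be any infinite cardinal, and let $R$ be an analytic quasi-order on a Borel set $X\subseteq\pre{\kappa}{2}$.
\begin{enumerate}[label={\upshape(\arabic*)},leftmargin=2pc]
\item There is an $\LL_{\kappa^+\omega}$-sentence $\varphi$, all of whose models are graphs of size $\kappa$, such that $R$ is classwise Borel isomorphic to embeddability on the models of $\varphi$.
\item Suppose that $\kappa^\omega=\kappa$, and let $E\subseteq R$ be an analytic equivalence relation on $X$. There is a Borel map $f$ from $X$ to the graphs on $\kappa$ such that for all $x,y\in X$
\[
x\mathrel{E}y\iff f(x)\cong f(y)\qquad\text{and}\qquad x\mathrel{R}y\iff f(x)\sqsubseteq f(y).
\]
\item If $2^{<\kappa}=\kappa>\omega$, then graphs can be replaced by set-theoretical trees in {\upshape(1)} and in {\upshape(2)}.
\end{enumerate}
\end{maintheorem}

Part (1) removes the cardinal hypothesis from the main theorem of~\cite{CMM} and uses only finite strings of quantifiers. With the Borel sets of the bounded topology, the hypothesis cannot simply be dropped (Proposition~\ref{prop:bounded}). Part (2) shows that graph isomorphism is complete whenever $\kappa^\omega=\kappa$, for instance for $\kappa=2^{\aleph_0}$. This answers the question from~\cite{HKM} in the negative. Part (3) answers \cite[Question~8.4]{CMM}.

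Under the usual cardinal hypothesis, the construction also reaches all unstable theories.

\begin{theorem}\label{thm:unstable}
Let $\kappa^{<\kappa}=\kappa>\omega$, and let $T$ be a complete unstable theory in a countable language. Then isomorphism between models of $T$ of size $\kappa$ is a complete analytic equivalence relation.
\end{theorem}

In particular, the isomorphism relation of any countable theory is Borel reducible to that of any unstable one. Friedman, Hyttinen and Kulikov~\cite{FHK} asked for such a reduction from classifiable to non-classifiable theories. Moreno~\cite{Mor} found continuous ones when $\kappa=\lambda^+=2^\lambda$ and $2^{\mathfrak c}\leq\lambda=\lambda^{\omega_1}$. Feldman and Moreno~\cite{FM} treated inaccessible $\kappa$ when the first theory has fewer than $\kappa$ models. Theorem~\ref{thm:unstable} settles the unstable case for every $\kappa=\kappa^{<\kappa}>\omega$. It does not extend in $\mathsf{ZFC}$ to all non-classifiable theories, by an independence result of~\cite{HK}.

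The proofs use the following ideas.
\begin{itemize}[leftmargin=2pc]
\item We regard a witness for $x\mathrel{R}y$ as an edge from $x$ to $y$, and assign to $x$ the approximations of paths ending in $x$. This replaces the normal forms of~\cite{LR,MR,CMM}, from which we take the idea of closing the witnesses under composition.
\item Witnesses for $E$ are given formal inverses, so that they act by isomorphisms. Over a countably directed index set, the lengths of coherent reduced paths stabilize, and no new paths appear in the limit. Partial isomorphisms generated by approximations of witnesses occur already in~\cite{SV}.
\item As in~\cite{MR,CMM}, labels are attached to trees by stems. Our stems have order type $\kappa$ instead of $\mathbb Z$.
\item For Theorem~\ref{thm:unstable} we turn trees into linear orders, in the spirit of~\cite{HT}. We then recover invariants of cuts from Ehrenfeucht--Mostowski models, following Shelah's method~\cite[Chapter~VIII]{Sh}.
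\end{itemize}

Section~\ref{sec:paths} contains the main construction. Sections~\ref{sec:labels}--\ref{sec:universality} prove the Main Theorem, and Section~\ref{sec:unstable} proves Theorem~\ref{thm:unstable}. In Section~\ref{sec:further} we show that for $\kappa^{<\kappa}=\kappa>\omega$ isomorphism, although complete, is not invariantly universal.

\section{Preliminaries and basic notions}

We work in $\mathsf{ZFC}$. Unless more is said, $\kappa$ is an arbitrary infinite cardinal.

\subsection{Borel and analytic sets}

Let $|A|\leq\kappa$. The \emph{Borel} subsets of $\pre{A}{\kappa}$ form the least family that contains the sets $\{z\mid z(a)=\beta\}$ and is closed under complements and unions of size $\leq\kappa$. This covers finite products of such spaces, and Borel subspaces such as $\pre{A}{2}$. A map is \emph{Borel} if preimages of Borel sets are Borel. A subset of a Borel set $Y$ is \emph{analytic} if it is the projection of a Borel subset of $Y\times\pre{\kappa}{\kappa}$.

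Each basic open set of the bounded topology on $\pre{\kappa}{2}$ is Borel in this sense. If $2^{<\kappa}=\kappa$ there are only $\kappa$-many of them, so we obtain the usual $\kappa^+$-Borel sets. Passing from functions to their graphs identifies $\pre{\kappa}{\kappa}$ with a Borel subset of $\pre{\kappa}{2}$. Hence Borel subsets of $\pre{\kappa}{2}$ account for all the standard Borel $\kappa$-spaces of~\cite{CMM}.

Below, \emph{closed} subsets of $\pre{A}{\kappa}$ are closed in the product topology, with $\kappa$ discrete.

\begin{lemma}\label{lem:closed}
If $X\subseteq\pre{\kappa}{2}$ is Borel, then every analytic subset of $X\times X$ is the projection of a closed subset of $(\pre{\kappa}{\kappa})^3$ to the first two coordinates.
\end{lemma}

\begin{proof}
Consider the projections of closed subsets of $\pre{A}{\kappa}\times\pre{\kappa}{\kappa}$. They include the generating sets and their complements. They are closed under unions of size $\kappa$, since one entry of the witness can name the index. They are closed under intersections of size $\kappa$, since one witness can code $\kappa$-many. So they include all Borel sets. To finish, code two witnesses by one.
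\end{proof}

\subsection{Structures of size $\kappa$}

For a countable relational language $\LL$, let $\Mod^\kappa_\LL$ be the set of $\LL$-structures on $\kappa$, identified with a power of $2$ through characteristic functions. Let $\Mod^\kappa_\varphi$ be the set of those satisfying $\varphi$. If $\varphi\in\LL_{\kappa^+\omega}$, this set is Borel, by induction on formulas. We write $M\sqsubseteq N$ if $M$ is isomorphic to a substructure of $N$. Both $\sqsubseteq$ and $\cong$ are analytic.

A family $(M_x)_{x\in X}$ of structures of size $\kappa$ is a \emph{Borel family} if there are a set $W$ of $\kappa$-many \emph{names} and surjections from subsets $W_x\subseteq W$ onto $M_x$ with the following property. For each atomic formula $\psi$, equality included, and each tuple $\bar a$ from $W$, the set of $x$ such that $\bar a$ lies in $W_x$ and names a tuple satisfying $\psi$ in $M_x$ is Borel.

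\begin{lemma}\label{lem:coding}
For every Borel family $(M_x)_{x\in X}$ there is a Borel map $f\colon X\to\Mod^\kappa_\LL$ such that $f(x)\cong M_x$ for all $x$.
\end{lemma}

\begin{proof}
Assume $W=\kappa$. Keeping only the least name of each element, we may assume that the surjections are bijections. By induction on $a<\kappa$, the sets $\{x\mid a\text{ is the $\xi$-th element of }W_x\}$ are Borel. Now transfer $M_x$ to $\kappa$ along the increasing enumeration of $W_x$.
\end{proof}

\subsection{Trees}

A \emph{set-theoretical tree} is a partial order in which the strict predecessors of each point are well-ordered. Their order type is the \emph{height} of the point. Embeddings do not lower heights. The \emph{cone} of $p$ is the set of points $\succeq p$, and $p$ is \emph{splitting} if its cone is not a chain. For each $\alpha<\kappa^+$, having height $\alpha$ is expressible in $\LL_{\kappa^+\omega}$, by recursion on $\alpha$.

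\subsection{Borel reducibility}

A \emph{reduction} of a relation $R$ on $X$ to a relation $S$ on $Y$ is a map $f\colon X\to Y$ with $x\mathrel{R}y\iff f(x)\mathrel{S}f(y)$. An analytic quasi-order, or equivalence relation, is \emph{complete} if every analytic relation of the same kind has a Borel reduction to it. Two quasi-orders are \emph{classwise Borel isomorphic} if there are Borel reductions in both directions that induce mutually inverse maps on the quotient orders.

\section{The partial orders $P_x$}\label{sec:paths}

\begin{definition}
A \emph{scheme} is a directed partial order $I$ of size $\leq\kappa$, together with equivalence relations $\sim_d$ on $\pre{\kappa}{\kappa}$ for $d\in I$, such that:
\begin{enumerate}[label={\upshape(A\arabic*)},leftmargin=3pc]
\item each $\sim_d$ has at most $\kappa$ classes, all Borel, and $\sim_e$ refines $\sim_d$ when $d\leq e$;
\item for all $z$ and all $\beta<\kappa$ there is $d$ such that $z'\sim_d z$ implies $z'(\beta)=z(\beta)$;
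\item if $z_e\sim_d z_d$ whenever $d\leq e$, then there is $z$ with $z\sim_d z_d$ for all $d$.
\end{enumerate}
It is \emph{countably directed} if every countable subset of $I$ has an upper bound.
\end{definition}

Write $[z]_d$ for the class of $z$. By (A2), every neighbourhood of $z$ contains $[z]_d$ for all large enough $d$.

\begin{lemma}\label{lem:schemes}
\begin{enumerate}[label={\upshape(\roman*)},leftmargin=2pc]
\item Every infinite $\kappa$ has a scheme.
\item If $\kappa^\omega=\kappa$, there is a countably directed scheme.
\item If $2^{<\kappa}=\kappa>\omega$, there is a scheme with $I=(\kappa,\leq)$. If $\kappa$ is also regular, we can take $z\sim_\alpha z'$ to mean $z\rest\alpha=z'\rest\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), let $I$ consist of the finite, respectively countable, subsets of $\kappa$, and let $\sim_d$ be agreement on $d$.

For (iii), fix a nondecreasing unbounded map $c\colon\kappa\to\cf(\kappa)$, the identity if $\kappa$ is regular. Let $z\sim_\alpha z'$ if for all $\beta<\alpha$
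\[
c(z(\beta))=c(z'(\beta))\quad\text{and}\quad\min(z(\beta),\alpha)=\min(z'(\beta),\alpha).
\]
There are at most $(\cf(\kappa)\cdot|\alpha+1|)^{|\alpha|}$ classes. This is at most $\kappa$: in the singular case use $2^{<\kappa}=\kappa$, and in the regular case use its consequence $\kappa^{<\kappa}=\kappa$. So (A1) holds, and (A2) is clear. In (A3), the value $c(z_\alpha(\beta))$ is the same for all $\alpha>\beta$. Hence the ordinals $z_\alpha(\beta)$, for $\alpha>\beta$, are bounded in $\kappa$, and therefore eventually constant. Let $z(\beta)$ be the eventual value.
\end{proof}

For the rest of the section fix a Borel set $X\subseteq\pre{\kappa}{2}$, a scheme, and two sets $F_0,F_1\subseteq X\times X\times\pre{\kappa}{\kappa}$ that are closed in $(\pre{\kappa}{\kappa})^3$. We assume:
\begin{equation}\label{eq:standing}
F_0=\emptyset,\quad\text{or the scheme is countably directed.}
\end{equation}
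Let $E$ be the equivalence relation on $X$ generated by the projection of $F_0$. Let $R$ be the quasi-order generated by $E$ and the projection of $F_1$.

Let $\Gamma_\infty$ be the directed multigraph on $X$ with an edge $(\varepsilon,x,y,z)$ from $x$ to $y$ for each $\varepsilon<2$ and $(x,y,z)\in F_\varepsilon$. For $d\in I$, let $\Gamma_d$ be its quotient, with vertices $[x]_d$ and edges $(\varepsilon,[x]_d,[y]_d,[z]_d)$. We regard these graphs as pairwise disjoint, and we put $\infty$ above all elements of $I$.

A \emph{letter} is an edge, or the formal inverse of an edge with $\varepsilon=0$; the inverse runs in the opposite direction. Letters with $\varepsilon=0$ are \emph{reversible}, and the others are \emph{irreversible}. A \emph{path} $p$ is a finite sequence of consecutive letters leading from a vertex $\src(p)$ to a vertex $\trg(p)$. It is reversible if all its letters are. The empty path at $v$ is $1_v$. Thus $x\mathrel{R}y$ if and only if $\Gamma_\infty$ has a path from $x$ to $y$, and $x\mathrel{E}y$ if and only if it has a reversible one.

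For $d\in I\cup\{\infty\}$, let $\mathbb F_d$ be the free group on the edges of $\Gamma_d$. Let $P^d$ be the set of paths of $\Gamma_d$ that are reduced as words of $\mathbb F_d$. If $\trg(p)=\src(q)$, then $p\cdot q$ is obtained by concatenating and reducing. An element of $P^d$ is determined by its word and either endpoint, so this product is cancellative. \emph{Reduction never removes an irreversible letter}, since its inverse is not a letter.

For $d\leq e$ and $p\in P^e$, let $p|d\in P^d$ be obtained by applying the quotient map to each letter and reducing. This operation respects endpoints and products, and it does not increase length. Moreover $(p|d)|d'=p|d'$ for $d'\leq d$.

\begin{lemma}\label{lem:threads}
Let $y\in X$. Suppose that $p_d\in P^d$ and $\trg(p_d)=[y]_d$ for each $d\in I$, and that $p_e|d=p_d$ whenever $d\leq e$. Then there is $p\in P^\infty$ with $\trg(p)=y$ and $p|d=p_d$ for all $d$.
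\end{lemma}

\begin{proof}
The length of $p_d$ is nondecreasing in $d$. If $F_0=\emptyset$, nothing ever cancels, so the length is constant. If $I$ is countably directed, the length is bounded. Indeed, otherwise we could choose $d_n$ with $p_{d_n}$ of length at least $n$, and the path at an upper bound of the $d_n$ would be infinite. In both cases the length has a maximum $n$, attained at some $d_0$. If $n=0$, let $p=1_y$.

Suppose $n>0$. For $d_0\leq d\leq e$ nothing cancels in $p_e|d$, so the $k$-th letter of $p_e$ is mapped to the $k$-th letter of $p_d$. For fixed $k$, these letters therefore have the same $\varepsilon$ and the same exponent, and their triples of classes cohere. By (A3) there is one triple $(x_k,y_k,z_k)$ that represents all of them. Each set $[x_k]_d\times[y_k]_d\times[z_k]_d$ meets $F_\varepsilon$. As $F_\varepsilon$ is closed, (A2) gives $(x_k,y_k,z_k)\in F_\varepsilon$.

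We obtain $n$ letters of $\Gamma_\infty$. They are consecutive and end at $y$, because this is so modulo each $\sim_d$. They form a reduced path $p$, because $p_{d_0}$ is reduced. Finally, $p|d=p_d$ for all $d\geq d_0$, and hence for all $d$.
\end{proof}

\begin{definition}
Let $P=\bigcup_{d\in I}P^d$, and write $\lev(p)=d$ for $p\in P^d$. Put $p\preceq q$ if $\lev(p)\leq\lev(q)$ and $q|\lev(p)=p$. For $x\in X$ and $p\in P$ let
\begin{align*}
P_x&=\{p\in P\mid\trg(p)=[x]_{\lev(p)}\},\\
\Lambda(p)&=\{1_{\src(p)}\}\cup\{q\mid q\text{ is an initial segment of $p$ with irreversible last letter}\}.
\end{align*}
A \emph{morphism} $g\colon P_x\to P_y$ is an injective order-preserving map such that $\Lambda(p)\subseteq\Lambda(g(p))$ for all $p$. It is an \emph{isomorphism} if it is bijective and its inverse is a morphism.
\end{definition}

Note that $|P|\leq\kappa$, that $P_x$ is downward closed, and that $\{x\mid p\in P_x\}=X\cap\trg(p)$ is Borel. Since $\emptyset\neq\Lambda(p)\subseteq P^{\lev(p)}$, morphisms preserve levels. They are also order embeddings: if $g(p)\preceq g(q)$ and $d=\lev(p)$, then $g(q|d)=g(q)|d=g(p)$, so $q|d=p$.

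\begin{proposition}\label{prop:main}
Let $x,y\in X$. Then $x\mathrel{R}y$ if and only if there is a morphism $P_x\to P_y$, and $x\mathrel{E}y$ if and only if there is an isomorphism $P_x\to P_y$.
\end{proposition}

\begin{proof}
Let $r\in P^\infty$ lead from $x$ to $y$, and define $g_r\colon P_x\to P_y$ by
\begin{equation}\label{eq:shift}
g_r(p)=p\cdot(r|\lev(p)).
\end{equation}
This map is injective by cancellation, and it preserves the order because it commutes with restrictions. It does not change $\src(p)$. An initial segment of $p$ that ends in an irreversible letter survives the reduction of the product. So $g_r$ is a morphism. If $r$ is reversible, then $g_{r^{-1}}$ is its inverse.

Conversely, let $g\colon P_x\to P_y$ be a morphism. The paths $p_d=g(1_{[x]_d})$ satisfy the hypothesis of Lemma~\ref{lem:threads}; let $p$ be the path given by that lemma. From $1_{[x]_d}\in\Lambda(p_d)$ we get $\src(p_d)=[x]_d$ for all $d$. Hence $\src(p)=x$, and $x\mathrel{R}y$. If $g$ is an isomorphism, then $\Lambda(p_d)=\{1_{[x]_d}\}$. So $p_d$ has no irreversible letter, and neither has $p$. Hence $x\mathrel{E}y$.
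\end{proof}

\section{Labels}\label{sec:labels}

We must next express $\Lambda$ in a finite language. For graphs the following theorem suffices.

\begin{fact}[Vop\v enka--Pultr--Hedrl\'in~\cite{VPH}]\label{fact:rigid}
Every set $A$ carries a binary relation $\rho$ such that the identity is the only map $j\colon A\to A$ with $(j(a),j(b))\in\rho$ for all $(a,b)\in\rho$.
\end{fact}

For trees we need a large family of mutually non-embeddable labels. We use the standard coding of stationary sets by ladders, due to Baumgartner~\cite{Bau} and Shelah~\cite[Chapter~VIII]{Sh}. As in~\cite{MR,CMM}, we attach ordinals to make the points definable.

\begin{lemma}\label{lem:labels}
Let $\kappa$ be uncountable. There are set-theoretical trees $Q_\ell$, for $\ell<\kappa$, of size at most $\kappa$ and each with a least element, such that:
\begin{enumerate}[label={\upshape(\roman*)},leftmargin=2pc]
\item $Q_\ell\not\sqsubseteq Q_{\ell'}$ whenever $\ell\neq\ell'$;
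\item every point of $Q_\ell$ is definable in $Q_\ell$ by an $\LL_{\kappa^+\omega}$-formula without parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda\leq\kappa$ be regular and uncountable. For each $\delta<\lambda$ of cofinality $\omega$, fix a strictly increasing cofinal sequence $\eta_\delta\in\pre{\omega}{\delta}$. Split these ordinals into disjoint stationary sets $S_\xi$, for $\xi<\lambda$. To obtain $B(\lambda,\xi)$, order $\pre{<\omega}{\lambda}\cup\{\eta_\delta\mid\delta\in S_\xi\}$ by inclusion, and place a new chain of type $\alpha+1$ directly above each finite sequence $s^\frown\alpha$.

The splitting points of $B(\lambda,\xi)$ are exactly the finite sequences. Among the splitting immediate successors of $s$, only $s^\frown\alpha$ has an immediate successor whose cone is a chain of type $\alpha+1$. So each finite sequence is definable. Then so are the points of the new chains and the $\eta_\delta$.

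Suppose that $j$ embeds $B(\lambda,\xi)$ into $B(\lambda,\xi')$. It maps $\pre{<\omega}{\lambda}$ injectively into itself. Let $C\subseteq\lambda$ be a club such that $s\in\pre{<\omega}{\gamma}\iff j(s)\in\pre{<\omega}{\gamma}$ for all $\gamma\in C$ and $s\in\pre{<\omega}{\lambda}$. Let $\delta\in S_\xi$ be a limit point of $C$. The point $j(\eta_\delta)$ lies above infinitely many finite sequences. So it equals $\eta_{\delta'}=\bigcup_n j(\eta_\delta\rest n)$ for some $\delta'\in S_{\xi'}$, and $\delta'\leq\delta$ because $\delta\in C$. If $\delta'<\delta$, any $\gamma\in C$ between them would bound $\eta_\delta$. Hence $\delta'=\delta$ and $\xi=\xi'$.

For regular $\kappa$, take $Q_\ell=B(\kappa,\ell)$. For singular $\kappa$, let $\mu=\cf(\kappa)^+$, and let $\langle\lambda_i\mid i<\cf(\kappa)\rangle$ be a sequence of regular cardinals above $\mu$ that is cofinal in $\kappa$. Index the labels by the $\kappa$-many pairs $(i,\xi)$ with $\xi<\lambda_i$. The tree $Q_{i,\xi}$ has a root and two cones directly above it. The first cone is $B(\lambda_i,\xi)$. The second is a chain of type $\kappa$ followed by $B(\mu,i)$. The second cone is the one whose least point has a unique immediate successor, so (ii) holds.

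The points of height $\geq\kappa$ in $Q_{i,\xi}$ are those of $B(\mu,i)$. Hence an embedding of $Q_{i,\xi}$ into $Q_{i',\xi'}$ forces $i=i'$. It must send $B(\lambda_i,\xi)$ into one of the two cones, and the second cone has no antichain of size $\lambda_i$. Hence $\xi=\xi'$.
\end{proof}

\section{Completeness}\label{sec:completeness}

We keep the setting of Section~\ref{sec:paths}, and first code $P_x$ by a graph. Fix an injection $\#\colon P\to\kappa$, and a relation $\rho$ on $\kappa$ as in Fact~\ref{fact:rigid}. Let $M$ be the disjoint union of $\kappa$ and $P$, with the relations
\[
R_1={\leq}\text{ on }\kappa,\qquad R_2=\rho,\qquad R_3={\preceq},\qquad R_4=\{(p,\#q)\mid q\in\Lambda(p)\}.
\]
Let $M_x$ be the substructure on $\kappa\cup P_x$. An \emph{$n$-flag with base $a$} is a cycle of length $n$ through $a$ whose other vertices are new, together with a new leaf joined to one of the two neighbours of $a$ on the cycle.

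\begin{definition}
The graph $G$ is obtained from the set $M$ as follows. Add a $3$-flag with base $a$ for each $a\in M$. For each $i$ and each $(a,b)\in R_i$, add a \emph{connecting path} of length $8$ from $a$ to $b$ with new inner vertices (a cycle if $a=b$), and a $(3+i)$-flag based at its first inner vertex. Let $G_x$ be the induced subgraph obtained in the same way from $M_x$.
\end{definition}

\begin{proposition}\label{prop:graphs}
For all $x,y\in X$, we have $x\mathrel{R}y\iff G_x\sqsubseteq G_y$ and $x\mathrel{E}y\iff G_x\cong G_y$.
\end{proposition}

\begin{proof}
A morphism $P_x\to P_y$, together with the identity of $\kappa$, is an injection $M_x\to M_y$ that maps each $R_i$ into $R_i$. It extends to an embedding $G_x\to G_y$. The extension is onto if the morphism is an isomorphism.

Conversely, let $j\colon G_x\to G_y$ be an embedding. A cycle that is not the cycle of a flag contains a whole connecting path. So the cycles of length at most $7$ are those of the flags. On such a cycle, the base is the unique vertex of degree at least $4$; for $3$-flags this uses that $R_1$ and $R_3$ are reflexive. Hence $j$ sends bases of $n$-flags to bases of $n$-flags, and in particular $M_x$ into $M_y$.

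Let $(a,b)\in R_i$ in $M_x$. The first inner vertex of its connecting path goes to the first inner vertex for some $(a',b')\in R_i$. The latter has only one neighbour in $M$, so $j(a)=a'$. Following the path, we get $j(b)=b'$. Thus $j$ maps each $R_i$ into $R_i$. By $R_1$ and $R_2$, it is the identity on $\kappa$. By $R_3$ and $R_4$, it restricts to a morphism $P_x\to P_y$. If $j$ is onto, the same applies to $j^{-1}$. Now use Proposition~\ref{prop:main}.
\end{proof}

Suppose next that $\kappa$ is uncountable and $I=(\kappa,\leq)$. Then $P$ is a set-theoretical tree in which $p$ has height $\lev(p)$. Assign distinct labels $Q_{q,k}$ from Lemma~\ref{lem:labels} to the pairs $(q,k)\in P\times2$.

\begin{definition}
The set-theoretical tree $\cT$ is obtained from $P$ as follows. For each $p\in P$, $q\in\Lambda(p)$ and $k<2$, place directly above $p$ a new chain of type $\kappa$, called a \emph{stem}. Above that stem place a copy $Q(p,q,k)$ of $Q_{q,k}$. Let $\cT_x$ consist of $P_x$ and the stems and copies attached to its points.
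\end{definition}

\begin{proposition}\label{prop:trees}
For all $x,y\in X$, we have $x\mathrel{R}y\iff\cT_x\sqsubseteq\cT_y$ and $x\mathrel{E}y\iff\cT_x\cong\cT_y$.
\end{proposition}

\begin{proof}
A morphism $g$ extends to an embedding that sends $Q(p,q,k)$ and its stem onto $Q(g(p),q,k)$ and its stem. The extension is onto if $g$ is an isomorphism.

Conversely, let $j\colon\cT_x\to\cT_y$ be an embedding. The points of height $\geq\kappa$ are exactly those in the copies of labels, and each copy is a cone. So $j$ sends each copy into a single copy. Fix $p\in P_x$ and $q\in\Lambda(p)$. By Lemma~\ref{lem:labels}(i), for each $k<2$ the copy $Q(p,q,k)$ is sent into some $Q(p_k,q,k)$. Here $q\in\Lambda(p_k)$, so $\lev(p_k)=\lev(q)=\lev(p)$.

The point $j(p)$ lies below points of two different copies. Hence $j(p)\in P_y$ and $j(p)\preceq p_0$. Its height is at least $\lev(p)$, so $j(p)=p_0$ and $q\in\Lambda(j(p))$. Thus $j$ restricts to a morphism $P_x\to P_y$. If $j$ is onto, the same applies to $j^{-1}$. Now use Proposition~\ref{prop:main}.
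\end{proof}

\begin{theorem}\label{thm:complete}
Let $\kappa^\omega=\kappa$. Let $E\subseteq R$ be an analytic equivalence relation and an analytic quasi-order on a Borel set $X\subseteq\pre{\kappa}{2}$. Then a single Borel map reduces $E$ to isomorphism and $R$ to embeddability of graphs on $\kappa$. If also $2^{<\kappa}=\kappa$, the same holds for set-theoretical trees.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:closed}, choose $F_0$ and $F_1$ with projections $E$ and $R$. The relations they generate are again $E$ and $R$. For graphs use the scheme of Lemma~\ref{lem:schemes}(ii). For trees use that of Lemma~\ref{lem:schemes}(iii), which is countably directed because $\kappa^\omega=\kappa$ implies $\cf(\kappa)>\omega$. The families $(G_x)$ and $(\cT_x)$ are Borel, with names from $G$ and $\cT$. Apply Lemma~\ref{lem:coding} and Propositions~\ref{prop:graphs} and~\ref{prop:trees}.
\end{proof}

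\section{Strongly invariant universality}\label{sec:universality}

It remains to axiomatize the range of the reduction. The next lemma does so once the individual points are definable.

\begin{lemma}\label{lem:axiom}
Let $U$ be an $\LL$-structure of size $\kappa$, let $X\subseteq\pre{\kappa}{2}$ be Borel, and let $U_x$, for $x\in X$, be substructures of size $\kappa$. Assume that:
\begin{enumerate}[label={\upshape(\alph*)},leftmargin=2pc]
\item for each $a\in U$, the set $X_a=\{x\mid a\in U_x\}$ is Borel;
\item for each $a\in U$, some $\LL_{\kappa^+\omega}$-formula $\theta_a(v)$ defines $\{a\}\cap U_x$ in every $U_x$;
\item for each $\alpha<\kappa$, there is $W_\alpha\subseteq U$ such that $x(\alpha)=1\iff U_x\cap W_\alpha\neq\emptyset$ for all $x\in X$.
\end{enumerate}
Then there is an $\LL_{\kappa^+\omega}$-sentence $\varphi$ whose models are exactly the isomorphic copies of the $U_x$. Moreover, there are Borel maps $f\colon X\to\Mod^\kappa_\varphi$ and $h\colon\Mod^\kappa_\varphi\to X$ with
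\[
f(x)\cong U_x,\qquad h(f(x))=x,\qquad f(h(N))\cong N.
\]
\end{lemma}

\begin{proof}
For any $\LL$-structure $N$, define $h(N)\in\pre{\kappa}{2}$ by
\[
h(N)(\alpha)=1\iff N\models\bigvee\nolimits_{a\in W_\alpha}\exists v\,\theta_a(v).
\]
Then $h$ is invariant under isomorphism and Borel on $\Mod^\kappa_\LL$, and $h(U_x)=x$. By induction on Borel sets $B\subseteq\pre{\kappa}{2}$, there are $\LL_{\kappa^+\omega}$-sentences $\sigma_B$ such that $N\models\sigma_B\iff h(N)\in B$.

Let $\varphi$ be the conjunction of
\[
\sigma_X,\qquad\forall v\bigvee\nolimits_{a\in U}\theta_a(v),\qquad\bigwedge\nolimits_{a\in U}\bigl(\exists v\,\theta_a(v)\leftrightarrow\sigma_{X_a}\bigr),
\]
and of all sentences $\forall\bar v\,(\bigwedge_i\theta_{a_i}(v_i)\to\psi(\bar v))$, where $\psi$ is an atomic or negated atomic formula, equality included, and $U\models\psi(\bar a)$. Each $U_x$ satisfies $\varphi$. If $N\models\varphi$, then $h(N)\in X$, and sending $a$ to the unique solution of $\theta_a$ in $N$ is an isomorphism from $U_{h(N)}$ onto $N$. Finally, $f$ is given by Lemma~\ref{lem:coding}.
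\end{proof}

The same diagram argument shows that a structure of size $\leq\kappa$ whose points are all $\LL_{\kappa^+\omega}$-definable is characterized up to isomorphism by an $\LL_{\kappa^+\omega}$-sentence. This applies to each label.

\begin{theorem}\label{thm:universal}
Let $\kappa$ be infinite, and let $R$ be an analytic quasi-order on a Borel set $X\subseteq\pre{\kappa}{2}$. There is an $\LL_{\kappa^+\omega}$-sentence $\varphi$, all of whose models are graphs of size $\kappa$, such that $R$ is classwise Borel isomorphic to ${\sqsubseteq}\rest\Mod^\kappa_\varphi$. If $2^{<\kappa}=\kappa>\omega$, the same holds for set-theoretical trees.
\end{theorem}

\begin{proof}
Let $F_0=\emptyset$, so that~\eqref{eq:standing} holds, and let $F_1$ project to $R$. For graphs use the scheme of Lemma~\ref{lem:schemes}(i), and put $U=G$ and $U_x=G_x$. For trees use that of Lemma~\ref{lem:schemes}(iii), and put $U=\cT$ and $U_x=\cT_x$. By Propositions~\ref{prop:graphs} and~\ref{prop:trees}, maps $f$ and $h$ as in Lemma~\ref{lem:axiom} witness the theorem. So we check the hypotheses of that lemma.

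Condition (a) is clear. For (c), let $W_\alpha$ consist of the paths $1_v\in P$ such that every $z\in v$ has $z(\alpha)=1$. Since $1_v\in P_x\iff x\in v$, condition (c) follows from (A2). For (b), the point is that all letters are now irreversible. Hence $\Lambda(p)$ is the set of all initial segments of $p$, and it determines $p$.

In $G_x$, the set $M_x$ and the relations $R_i$ are first-order definable from the flags, uniformly in $x$. Each $\alpha<\kappa$ is defined by its position in the well-order $R_1$. A point $p\in P$ is defined as the element whose $R_4$-successors are exactly the ordinals $\#q$ with $q\in\Lambda(p)$. This formula has no solution when $p\notin P_x$. Every other vertex is defined by its position in the finite graph added for an element $a$, or for a pair $(a,b)\in R_i$. Here the leaves break the symmetry of the flags.

In $\cT_x$, the set $P_x$ consists of the points of height $<\kappa$ with at least two immediate successors. The roots of the copies of labels are the points of height $\kappa$. By the remark before the theorem, a formula can say that the cone of such a root is isomorphic to $Q_{q,k}$. The copy is attached to the largest point of $P_x$ below it. So ``$q\in\Lambda(v)$'' is expressible for each $q$, and each $p$ is defined by the value of $\Lambda(p)$. The root of $Q(p,q,k)$ is then definable. So are the points of its stem, by their heights, and the points of the copy, by Lemma~\ref{lem:labels}(ii).
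\end{proof}

Theorems~\ref{thm:complete} and~\ref{thm:universal} together give the Main Theorem.

\section{Isomorphism between models of unstable theories}\label{sec:unstable}

In this section $\kappa^{<\kappa}=\kappa>\omega$, and $E$ is an analytic equivalence relation on a Borel set $X\subseteq\pre{\kappa}{2}$. We apply Section~\ref{sec:paths} with $F_0$ projecting to $E$, with $F_1=\emptyset$, and with the scheme of agreement on $\alpha$, for $\alpha<\kappa$. We identify the vertex $[x]_\alpha$ with $x\rest\alpha$.

Free groups are orderable, so we can fix on each $\mathbb F_\alpha$ a linear order invariant under right multiplication. It orders the $\alpha$-th level of $P_x$. Let $K_x$ be $P_x$ with the lexicographic order. That is, $p<q$ if $p\prec q$, or if $p$ and $q$ are incomparable and $p|\alpha$ precedes $q|\alpha$ at the least $\alpha$ where these differ. The cones of $P_x$ are convex in $K_x$.

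Fix pairwise disjoint stationary sets $S_\nu\subseteq\kappa$, for $\nu\in\pre{<\kappa}{2}$, where $S_\nu$ consists of ordinals of cofinality $\omega$ above $\lh(\nu)$. Put $S(z)=\bigcup_{\alpha<\kappa}S_{z\rest\alpha}$.

\begin{definition}
An initial segment $D$ of $K_x$ is \emph{marked} if there are $\nu$, $\delta\in S_\nu$, and a $\preceq$-chain $\langle p_\alpha\mid\alpha<\delta\rangle$ cofinal in $D$, such that $\lev(p_\alpha)=\alpha$ for all $\alpha$ and $\src(p_{\lh(\nu)})=\nu$.

The linear order $J_x$ is obtained from $K_x$ by inserting a \emph{block} between an initial segment $D$ and its complement in the following cases.
\begin{itemize}[leftmargin=2pc]
\item If $D$ is marked, the block is a decreasing sequence of $\kappa$ copies of $\mathbb Z$.
\item If $D$ is not marked, and either $D$ has cofinality $\omega$ or $K_x\setminus D$ has coinitiality $\omega$, the block is one copy of $\mathbb Z$.
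\end{itemize}
\end{definition}

An inserted point can be named by a monotone $\omega$-sequence from $P$ that determines $D$, together with a position in the block. There are $\kappa$-many names. The definition is built from the conditions ``$p\in P_x$'' by quantifying over fixed sets of size at most $\kappa^{<\kappa}=\kappa$. So $(J_x)_{x\in X}$ is a Borel family.

Let $u=\langle u_\gamma\mid\gamma<\kappa\rangle$ be strictly increasing in a linear order, and let $\delta<\kappa$ be a limit ordinal. We write $\gap(u,\delta)$ for the coinitiality of the set of upper bounds of $u\rest\delta$. If $u$ is strictly decreasing, $\gap(u,\delta)$ is the cofinality of the set of lower bounds of $u\rest\delta$.

\begin{lemma}\label{lem:orders}
Let $x,y\in X$.
\begin{enumerate}[label={\upshape(\roman*)},leftmargin=2pc]
\item If $x\mathrel{E}y$, then $J_x\cong J_y$.
\item There is a strictly increasing $\kappa$-sequence $a$ in $J_x$ with $\gap(a,\delta)=\kappa$ for all $\delta\in S(x)$.
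\item For every strictly monotone $\kappa$-sequence $u$ in $J_y$ there are $z\mathrel{E}y$ and a club $C$ such that $\gap(u,\delta)=\omega$ for all $\delta\in C\setminus S(z)$ of cofinality $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the isomorphism $g_r$ of~\eqref{eq:shift} preserves levels, sources and the lexicographic order. So it preserves marked segments in both directions. For (ii), take $a_\alpha=1_{x\rest\alpha}$. If $\delta\in S(x)$, then $a\rest\delta$ generates a marked segment.

For (iii), suppose first that one block contains a final segment of $u$. Then the block is of the first kind and $u$ is decreasing. For club many $\delta$, the sequence $u\rest\delta$ is coinitial in the union of the first $\delta$ copies of $\mathbb Z$. The next copy gives $\gap(u,\delta)=\omega$, and we take $z=y$.

Otherwise each block, being convex, contains boundedly many terms of $u$. Distinct blocks are separated by points of $K_y$. So $u$ is interleaved with a strictly monotone $\kappa$-sequence from $K_y$, and the two have the same gaps on a club. We may therefore assume that $u$ lies in $K_y$. If $u$ is decreasing and $\cf(\delta)=\omega$, then a block is inserted immediately below $u\rest\delta$. Every block ends with a copy of $\mathbb Z$, so $\gap(u,\delta)=\omega$. Again we take $z=y$.

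Finally, let $u$ be increasing, and let $D_\delta$ be the initial segment of $K_y$ generated by $u\rest\delta$. If $\cf(\delta)=\omega$, then $\gap(u,\delta)=\omega$ unless $D_\delta$ is marked. Say that $p\in P_y$ \emph{captures} a sequence if the cone of $p$ contains a final segment of it. Points that capture the same sequence are comparable. So the points capturing $u$ form a chain $\langle b_\alpha\mid\alpha<\theta\rangle$, where $\theta\leq\kappa$ and $\lev(b_\alpha)=\alpha$. If $\theta=\kappa$, Lemma~\ref{lem:threads} gives $z\mathrel{E}y$ with $\src(b_\alpha)=z\rest\alpha$ for all $\alpha$. If $\theta<\kappa$, let $z=y$.

There is a club $C$ of limit ordinals $\delta$ such that:
\begin{enumerate}[label={\upshape(\alph*)},leftmargin=2pc]
\item $\lev(u_\gamma)<\delta$ for all $\gamma<\delta$;
\item if $\alpha<\delta$ and $\alpha\leq\theta$, there is $\gamma<\delta$ with $b_\beta\preceq u_{\gamma'}$ for all $\beta<\alpha$ and $\gamma'\geq\gamma$;
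\item if $\theta<\kappa$, then $\delta>\theta$ and no point of level $\theta$ captures $u\rest\delta$.
\end{enumerate}
For (c), note that if $\lev(u_\gamma)\geq\theta$, then the cone of $u_\gamma|\theta$ is convex and contains no final segment of $u$. So it contains boundedly many terms, and we take $\delta$ closed under these bounds.

Suppose that $\delta\in C$ and that $\langle p_\alpha\mid\alpha<\delta'\rangle$ witnesses that $D_\delta$ is marked. Each $p_\alpha$ captures $u\rest\delta$, since cones are convex. Hence $\delta'\leq\delta$ by (a), and $\delta'\leq\theta$ by (c). By (b), $p_\alpha=b_\alpha$ for all $\alpha<\delta'$. If $\delta'<\delta$, then (b) gives a point of $D_\delta$ above the whole chain, which is impossible. So $\delta'=\delta$, and $\theta=\kappa$ by (c). It follows that $\delta\in S(z)$.
\end{proof}

Now fix a complete unstable theory $T$ in a countable language, which we may take to be relational. We use the following standard consequence of the order property; see \cite[Chapters~II and~VII]{Sh}.

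\begin{fact}\label{fact:EM}
There are a formula $\psi(\bar v,\bar w)$, countably many Skolem function symbols, and for each infinite linear order $J$ a model $\EM(J)$ of $T$, with the following properties. The Skolem expansion of $\EM(J)$ is generated by finite tuples $\mathbf c(s)$, for $s\in J$. The truth value of a first-order formula of the expanded language at $\mathbf c(s_1),\dots,\mathbf c(s_n)$ depends only on the order type of $(s_1,\dots,s_n)$, and not on $J$. Finally, $\psi(\mathbf c(s),\mathbf c(t))$ holds if and only if $s<t$.
\end{fact}

For a tuple $\tau$ of terms we abbreviate $\tau(\mathbf c(s_1),\dots,\mathbf c(s_n))$ by $\tau(\bar s)$. The isomorphism in the next lemma need not respect the Skolem functions.

\begin{lemma}\label{lem:EM}
Let $J$ and $J'$ be linear orders of size $\kappa$ with $\EM(J)\cong\EM(J')$, and let $a$ be a strictly increasing $\kappa$-sequence in $J$. Then there are a finite set $\mathcal S$ of strictly monotone $\kappa$-sequences in $J'$ and a club $C$ with the following property: if $\delta\in C$ and $\gap(a,\delta)=\kappa$, then $\gap(u,\delta)\neq\omega$ for some $u\in\mathcal S$.
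\end{lemma}

\begin{proof}
Let $j\colon\EM(J)\to\EM(J')$ be an isomorphism. There are an unbounded set $A_0\subseteq\kappa$, a tuple $\tau$ of terms, and increasing $n$-tuples $\bar s_\alpha=(s^i_\alpha)_{i<n}$ from $J'$ such that $j(\mathbf c(a_\alpha))=\tau(\bar s_\alpha)$ for $\alpha\in A_0$. Fix a uniform ultrafilter on $\kappa$ containing $A_0$. The words ``almost all'' refer to it.

\emph{Step 1: choice of $\mathcal S$ and $C$.} An \emph{end} of $J'$ is a nonempty initial segment without maximum, oriented upwards, or a nonempty final segment without minimum, oriented downwards. Within an end, ``beyond'' and ``cofinal'' refer to its orientation. A \emph{tail} of an end is the set of its points beyond a given one.

Call $i<n$ \emph{constant} if $s^i_\alpha$ has the same value for almost all $\alpha$. If $i$ is not constant, consider the initial segment $\{t\mid t<s^i_\alpha\text{ for almost all }\alpha\}$. Either it or its complement contains almost all $s^i_\alpha$. That set is an end $e(i)$, and for each $t\in e(i)$, almost all $s^i_\alpha$ lie beyond $t$.

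For the finitely many ends $e$ that arise, choose pairwise disjoint tails $H_e$ that omit the values of the constant coordinates. The sets $H_e$ are convex. Shrinking $A_0$ within the ultrafilter, we may assume that for all $\alpha\in A_0$ the constant coordinates take their constant values, and $s^i_\alpha\in H_{e(i)}$ for the other $i$.

Call $e$ \emph{short} if it has a cofinal subset of size $<\kappa$, and \emph{long} otherwise. For each long $e$, fix a strictly monotone cofinal $\kappa$-sequence $u^e$ in $H_e$. Let $\mathcal S$ consist of these sequences. Since $\kappa$ is regular, there are an unbounded $A\subseteq A_0$ and points $m_e\in H_e$, for $e$ short, such that $m_e$ is beyond $s^i_\alpha$ whenever $\alpha\in A$ and $e(i)=e$.

For each $\gamma<\kappa$, choose $\beta(\gamma)\in A_0\setminus\gamma$ such that $s^i_{\beta(\gamma)}$ is beyond $m_{e(i)}$ when $e(i)$ is short, and beyond $u^{e(i)}_\gamma$ when $e(i)$ is long. Almost every ordinal is a possible choice. Let $C$ be a club of limit ordinals $\delta$ such that:
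\begin{itemize}[leftmargin=2pc]
\item $A\cap\delta$ is unbounded in $\delta$, and $\beta(\gamma)<\delta$ for all $\gamma<\delta$;
\item if $\alpha\in A_0\cap\delta$ and $e(i)$ is long, then $u^{e(i)}_\gamma$ is beyond $s^i_\alpha$ for some $\gamma<\delta$.
\end{itemize}

Suppose towards a contradiction that $\delta\in C$, that $\gap(a,\delta)=\kappa$, and that $\gap(u^e,\delta)=\omega$ for all long $e$. Let $\langle b_\xi\mid\xi<\kappa\rangle$ be strictly decreasing and coinitial in the upper bounds of $a\rest\delta$. For long $e$, let $\langle w^e_k\mid k<\omega\rangle$ be a strictly monotone sequence in $H_e$ that approaches the cut of $u^e\rest\delta$ from the far side. Thus each $w^e_k$ is beyond $u^e\rest\delta$, and no point of $J'$ lies between the two sequences.

\emph{Step 2: a tuple $\bar r$ with $\neg\psi(j(\mathbf c(b_\xi)),\tau(\bar r))$ for unboundedly many $\xi$.} Fix $\xi$, and write $j(\mathbf c(b_\xi))=\sigma(\bar t)$ with $\bar t$ a finite tuple from $J'$. Choose $\gamma<\delta$ and $k<\omega$ such that, for each long $e$, the interval between $u^e_\gamma$ and $w^e_k$ contains no entry of $\bar t$. Let $\beta=\beta(\gamma)<\delta$. The entries of $\bar s_\beta$ in $H_e$ lie in this interval. For each long $e$, replace them by points $w^e_{k'}$ with $k'>k$, arranged in the same order. Call the resulting increasing tuple $\bar r_\xi$.

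The tuples $(\bar t,\bar r_\xi)$ and $(\bar t,\bar s_\beta)$ have the same order type. Since $a_\beta<b_\xi$, we have $\neg\psi(\sigma(\bar t),\tau(\bar s_\beta))$, and hence $\neg\psi(j(\mathbf c(b_\xi)),\tau(\bar r_\xi))$. The tuple $\bar r_\xi$ is determined by an ordinal below $\delta$ and finitely many integers. So one tuple $\bar r$ equals $\bar r_\xi$ for unboundedly many $\xi<\kappa$.

\emph{Step 3: $\psi(j(\mathbf c(a_\alpha)),\tau(\bar r))$ holds for all $\alpha\in A\cap\delta$.} The tuples $\bar r$ and $\bar s_{\beta(\delta)}$ are increasing and agree on the constant coordinates. In both of them, each other coordinate $i$ lies in $H_{e(i)}$, beyond every entry of $\bar s_\alpha$ in that set. So $(\bar s_\alpha,\bar r)$ and $(\bar s_\alpha,\bar s_{\beta(\delta)})$ have the same order type. The claim follows because $a_\alpha<a_{\beta(\delta)}$.

\emph{Step 4: the contradiction.} The tuple $\bar d=j^{-1}(\tau(\bar r))$ is given by terms in finitely many points of $J$. Take $\alpha\in A\cap\delta$ and $\xi$ with $\bar r_\xi=\bar r$, both so large that none of these points lies in $[a_\alpha,b_\xi]$. Then $\psi(\mathbf c(a_\alpha),\bar d)$ and $\psi(\mathbf c(b_\xi),\bar d)$ have the same truth value. This contradicts Steps 2 and~3.
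\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
The models $\EM(J_x)$ have size $\kappa$. They form a Borel family, whose names are terms applied to names for points of $J_x$. By Lemma~\ref{lem:coding}, it suffices to show that $x\mathrel{E}y\iff\EM(J_x)\cong\EM(J_y)$. The forward direction follows from Lemma~\ref{lem:orders}(i).

Suppose that $\EM(J_x)\cong\EM(J_y)$. Let $a$ be as in Lemma~\ref{lem:orders}(ii), and let $\mathcal S$ and $C$ be given by Lemma~\ref{lem:EM}. For $u\in\mathcal S$, let $z_u\mathrel{E}y$ and $C_u$ be given by Lemma~\ref{lem:orders}(iii). Assume that $x\neq z_u$ for all $u\in\mathcal S$. Then there is $\alpha$ such that $x\rest\alpha\neq z_u\rest\alpha$ for all $u$, so $S_{x\rest\alpha}$ is disjoint from every $S(z_u)$. Pick $\delta\in S_{x\rest\alpha}$ lying in $C$ and in every $C_u$. Then $\gap(a,\delta)=\kappa$, while $\gap(u,\delta)=\omega$ for all $u\in\mathcal S$. This contradicts Lemma~\ref{lem:EM}. Hence $x=z_u$ for some $u$, and $x\mathrel{E}y$.
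\end{proof}

\section{Further results and open problems}\label{sec:further}

We record two limits to further improvement. The first concerns the choice of Borel structure when $2^{<\kappa}>\kappa$. It applies, for example, to $\kappa=\omega_1$ when $2^{\aleph_0}=2^{\aleph_1}$.

\begin{proposition}\label{prop:bounded}
Suppose that $\omega\leq\lambda<\kappa$ and $2^{2^\lambda}>2^\kappa$. Then there is a quasi-order on $\pre{\kappa}{2}$, clopen in the bounded topology, whose quotient order is not isomorphic to that of ${\sqsubseteq}\rest\Mod^\kappa_\varphi$ for any $\LL_{\kappa^+\kappa}$-sentence $\varphi$.
\end{proposition}

\begin{proof}
There are $2^{2^\lambda}$ pairwise non-isomorphic linear orders on $\pre{\lambda}{2}$. Each induces a clopen quasi-order through $x\mapsto x\rest\lambda$. There are only $2^\kappa$ sentences.
\end{proof}

The second shows that part (1) of the Main Theorem has no analogue for isomorphism. We use three known facts about $\kappa=\kappa^{<\kappa}>\omega$.
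\begin{itemize}[leftmargin=2pc]
\item There is an analytic subset of $\pre{\kappa}{2}$ that is not Borel \cite[Theorem~18]{FHK}.
\item The isomorphism-invariant Borel subsets of $\Mod^\kappa_\LL$ are exactly those defined by $\LL_{\kappa^+\kappa}$-sentences \cite[Theorem~24]{FHK}.
\item Each structure $N$ of size $\kappa$ has a Scott sentence in $\LL_{\kappa^+\kappa}$, whose models are exactly the structures $\LL_{\infty\kappa}$-equivalent to $N$~\cite{Cha}.
\end{itemize}

\begin{proposition}
Let $\kappa^{<\kappa}=\kappa>\omega$. There is an analytic equivalence relation that is not Borel bi-reducible with ${\cong}\rest\Mod^\kappa_\varphi$ for any $\LL_{\kappa^+\kappa}$-sentence $\varphi$.
\end{proposition}

\begin{proof}
Let $A\subseteq\pre{\kappa}{2}$ be analytic and not Borel. Let $x\mathrel{E}y$ if $x=y$ or $x,y\in A$. Suppose that $f$ is a Borel reduction of $E$ to ${\cong}\rest\Mod^\kappa_\varphi$, and that $h$ is a Borel reduction in the other direction. Fix $x_0\in A$, and let $N_0=f(x_0)$. The isomorphism class of $N_0$ is not Borel, since its preimage under $f$ is $A$.

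If $h(N)\notin A$, then the class of $N$ is the Borel set $h^{-1}\{h(N)\}$. Hence $h(N_0)\in A$, and $h(N)\notin A$ for every $N\in\Mod^\kappa_\varphi$ with $N\not\cong N_0$. The class of each such $N$ is thus defined by an $\LL_{\kappa^+\kappa}$-sentence, so $N$ is not $\LL_{\infty\kappa}$-equivalent to $N_0$. Therefore $\varphi$ and the Scott sentence of $N_0$ together define the class of $N_0$. So this class is Borel, a contradiction.
\end{proof}

The hypothesis $\kappa^\omega=\kappa$ in Theorem~\ref{thm:complete} served only to provide a countably directed scheme. Some hypothesis is needed, as the case $\kappa=\omega$ shows.

\begin{question}
Is isomorphism of graphs of size $\omega_1$ complete when the continuum hypothesis fails?
\end{question}

The trees $\cT_x$ have height greater than $\kappa$, and the proof of Proposition~\ref{prop:trees} depends on this. In particular, we do not settle \cite[Question~8.3]{CMM}, on combinatorial trees and trees of countable height. Likewise, the argument of Section~\ref{sec:unstable} needs $j$ to be onto, so it says nothing about embeddability of linear orders. That relation is known to be complete under additional hypotheses~\cite{HKM}.

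\begin{question}
Let $\kappa^{<\kappa}=\kappa>\omega$. Does $\mathsf{ZFC}$ prove that embeddability is complete on set-theoretical trees of size $\kappa$ and height at most $\kappa$? Does it prove this for linear orders of size $\kappa$ (compare \cite[Question~11.3]{MR})?
\end{question}

\end{document}
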